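\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\defn}[1]{\medskip\noindent{\sc #1:}}

\title[Linear volume growth for closed orbits]{Linear volume growth for closed orbits of three dimensional flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the complement of a typical closed orbit of period at most $T$, for a transitive Anosov flow in dimension three, has simplicial volume at least $cT$. For a closed hyperbolic surface, this determines the order of growth of the hyperbolic volume of the complement of a typical closed geodesic in the unit tangent bundle: it is comparable to the length. Earlier lower bounds were sublinear. The proof builds a bounded $3$--cocycle out of a Markov partition. As an application, every non-singular $C^{1+\beta}$ flow with positive entropy on a closed oriented $3$--manifold has exponentially many links of closed orbits, with a fixed number of components, whose volume grows at least linearly with the period.
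\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\vf$ be a flow on a closed oriented Riemannian $3$--manifold $M$. A \emph{link} of $\vf$ is a finite union $\Lambda$ of closed orbits, and $\per(\Lambda)$ is the sum of their least periods. The simplicial volume $\|M\setminus\Lambda\|$ measures how intricately $\Lambda$ is knotted. Up to a universal factor, it is the total volume of the hyperbolic pieces of $M\setminus\Lambda$. We want to compare it with the period. Let $\ve>0$.

\defn{$\ve$--dense link} A link is \emph{$\ve$--dense} if it passes within distance $\ve$ of every point of $M$.

\begin{maintheorem}
Let $\vf$ be a smooth transitive Anosov flow on a closed oriented $3$--manifold $M$. There is $\ve>0$ for which the following hold.
\begin{enumerate}[{\rm(1)}]
\item For every $\delta>0$ there is $c>0$ such that, for all large $T$, at most $e^{\delta T}$ closed orbits $\gamma$ are $\ve$--dense and satisfy $\per(\gamma)\le T$ and $\|M\setminus\gamma\|\le cT$.
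\item There are $c,\kappa>0$ such that, for all large $T$, the proportion of closed orbits of period at most $T$ that satisfy $\|M\setminus\gamma\|\le cT$ is at most $e^{-\kappa T}$.
\end{enumerate}
\end{maintheorem}

Both parts come from an explicit inequality for individual links, Theorem \ref{t.alt}. Since $\delta$ is arbitrary, part (1) applies to every exponentially growing family of $\ve$--dense closed orbits.

The motivating case is the geodesic flow of a closed oriented hyperbolic surface $\cS$. We identify a primitive oriented closed geodesic with the corresponding closed orbit in $T^1\cS$.

\begin{corollary}\label{c.surface}
There are $c,C,\kappa>0$ such that, for all large $T$, all but a proportion $e^{-\kappa T}$ of the primitive closed geodesics $\gamma$ of $\cS$ with length at most $T$ have a hyperbolic complement $T^1\cS\setminus\gamma$, with
$$c\,{\rm length}(\gamma)\le\Vol(T^1\cS\setminus\gamma)\le C\,{\rm length}(\gamma).$$
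\end{corollary}

Only the lower bound is new. Exceptions cannot be avoided: the images of a filling geodesic under the mapping class group have homeomorphic complements and unbounded lengths.

The Main Theorem also has consequences without uniform hyperbolicity. Buzzi, Crovisier \& Lima \cite{BCL}, building on Lima \& Sarig \cite{LS}, code each homoclinic class of measures of a three dimensional flow by an irreducible Markov flow. Their coding lets us prove the next theorem.

\begin{theorem}\label{t.general}
Let $\vf$ be generated by a non-singular $C^{1+\beta}$ vector field $(\beta>0)$ on a closed oriented $3$--manifold $M$, and let $\mu$ be an ergodic measure with positive entropy. There are a link $L$ and $c>0$ such that, for all large $T$, at least $e^{cT}$ closed orbits $\gamma$ homoclinically related to $\mu$ satisfy
$$\per(\gamma)\le T\quad\text{and}\quad\|M\setminus(L\cup\gamma)\|\ge cT.$$
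\end{theorem}

The volume of geodesic complements has been studied by several authors:
\begin{enumerate}[$\circ$]
\item Foulon \& Hasselblatt showed that the complement of a filling geodesic is hyperbolic \cite{FH}.
\item Bergeron, Pinsky \& Silberman proved the linear upper bound \cite{BePS}.
\item Brandts, Pinsky \& Silberman observed linear growth numerically, for links on the modular surface \cite{BrPS}.
\item Rodr\'iguez-Migueles bounded the volume from below by the number of homotopy classes of arcs that the geodesic traces in a pants decomposition. He obtained sequences of geodesics of length $T$ with volume at least of order $T/\log T$ \cite{RM}.
\item Cremaschi, Rodr\'iguez-Migueles \& Yarmola estimated the volume for filling collections of simple curves \cite{CRY}.
\item Cremaschi, Krifka, Mart\'inez-Granado \& Vargas Pallete gave a sublinear lower bound for generic geodesics \cite{CKMV}.
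\end{enumerate}
These works leave open whether the linear upper bound is the typical order of growth. Counting arcs cannot decide this. Only $e^{O(s)}$ classes of arcs have length at most $s$, so a geodesic of length $T$ traces $O(T/\log T)$ different classes. We know of no earlier linear lower bound for typical orbits.

For general flows, Franks \& Williams showed that positive entropy forces infinitely many knot types in $S^3$ \cite{FW}. Meiwes recovered the entropy from the growth of homotopy classes in link complements \cite{Meiwes}. Theorem \ref{t.general} shows that entropy also forces volume.

We do not determine whether the ratio of volume to length converges, or whether $L$ can be omitted from Theorem \ref{t.general}. Surfaces with cusps are not treated.

\subsection{Method of proof}

We follow the principle of Markov partitions, which for uniformly hyperbolic flows goes back to Ratner \cite{Ratner} and Bowen \cite{Bowen73}, and which also appears in \cite{BCL}. The flow is replaced by one family of rectangles with product structure, whose holonomies have the Markov property, and this family serves all orbits at once. We use it as follows.
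\begin{enumerate}[(1)]
\item In a rectangle, list the points of $\Lambda$ along the stable direction. Record on which side of a boundary between Markov strips each point lies. Four alternating points span a tree, which we call a \emph{comb}.
\item The ends of a lifted comb cut the cusps of the universal cover of $M\setminus\Lambda$ into arcs. These arcs define a $3$--cocycle.
\item By the Markov property, at most $16$ of these cocycles are nonzero on any given simplex. So their sum is bounded independently of $\Lambda$.
\item By a Sperner argument, each comb contributes an odd number to the evaluation on the fundamental class. Hence the volume dominates the number of alternations.
\item A link with few alternations has a short description, so such links are rare.
\item In a flow with positive entropy, surgery on three closed orbits turns a suitable horseshoe into Ghrist's universal template. This reduces Theorem \ref{t.general} to the Anosov case.
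\end{enumerate}

Steps (2)--(4) are the main new ingredient. Several other ideas are borrowed. Bounding volume by a bounded cocycle is due to Gromov \cite{Gromov}. Combs were suggested by the hinge tetrahedra in the veering triangulations of Agol \cite{Agol} and Gu\'eritaud \cite{Gueritaud}, although we use no result about them. The alternation count is modelled on Wilber's bound for binary search trees \cite{Wilber}, a subject linked to hyperbolic volume by Sleator, Tarjan \& Thurston \cite{STT}. The description in step (5) is the Burrows--Wheeler transform \cite{BuW}.

\subsection{Preliminaries}

\subsubsection{Simplicial volume}
Let $M_\Lambda$ be $M$ minus open tubes around the components of $\Lambda$. Then $\|M\setminus\Lambda\|$ is the infimum of the $\ell^1$ norms of the real singular cycles representing $[M_\Lambda,\partial M_\Lambda]$. We need two facts \cite{Gromov}, \cite[Chapter 6]{Thurston}.
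\begin{enumerate}[(V1)]
\item[(V1)] Simplicial volume does not increase under Dehn filling, nor under degree one maps of pairs.
\item[(V2)] A hyperbolic manifold of finite volume has simplicial volume $\Vol/v_3$, where $v_3$ is the volume of the regular ideal tetrahedron.
\end{enumerate}

\subsubsection{The orbit space}
Let $\vf$ be Anosov, and lift it to the universal cover $\wt M$. The orbit space $\cO$ is a plane, and $\wt M\to\cO$ is a trivial principal $\R$--bundle \cite{Barbot,Fenley}. The weak stable and weak unstable foliations project to transverse foliations of $\cO$ by properly embedded lines. We call them \emph{vertical} and \emph{horizontal}, respectively. A vertical and a horizontal leaf meet at most once. Each leaf contains at most one point that comes from a closed orbit.

\subsubsection{Markov partitions}
A transitive Anosov flow in dimension three has a Markov partition \cite{Ratner}. This is a finite family of disjoint closed rectangles, transverse to the flow and meeting every orbit, with vertical sides in weak stable leaves and horizontal sides in weak unstable leaves. It has the following properties.
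\begin{enumerate}[(M1)]
\item[(M1)] Each rectangle is tiled by finitely many vertical strips, called simply \emph{strips}. The first return map sends the interior of each strip onto the interior of a horizontal subrectangle of full width, preserving both foliations. These images tile the rectangles.
\item[(M2)] Return times are bounded away from $0$ and $\infty$. An orbit avoiding the sides of the strips is determined by the sequence of strips it visits.
\end{enumerate}
A \emph{dividing segment} is a common side of two strips.

Lifts of rectangles to $\wt M$ project injectively to $\cO$. Suppose that two distinct lifts $R,R'$ have projections whose interiors meet, and that $R'$ is reached later. Iterating (M1) shows that, in $\cO$, the set $R\cap R'$ has the full width of $R'$ and lies in one strip of $R$. This gives the form of the Markov property that we use:
\begin{enumerate}[(M3)]
\item[(M3)] The vertical leaf containing a dividing segment of $R$ misses the interior of $R'$.
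\end{enumerate}

\subsection{Standing assumptions}
Until the end of Section \ref{s.count}, $\vf$ is as in the Main Theorem and a Markov partition is fixed. We also fix $\ve$ given by the next lemma, which is proved in Appendix \ref{app}.

\begin{lemma}\label{l.small}
There are $\ve,s_0>0$ with the following properties, for every lift $R\subset\wt M$ of a rectangle.
\begin{enumerate}[{\rm(1)}]
\item Given two distinct vertical leaves crossing $R$, there is $s_1$ such that no set of diameter at most $5\ve$ meeting $\vf^{[s_1,\infty)}R$ has a projection meeting both leaves. The same holds for horizontal leaves and $\vf^{(-\infty,-s_1]}R$.
\item If a set of diameter at most $5\ve$ meets $\vf^{s}R$ and $\vf^{-s'}R$ with $s,s'\ge0$, then $s+s'\le s_0$.
\end{enumerate}
\end{lemma}

\defn{Admissible link} A closed orbit is \emph{exceptional} if it lies in the weak stable or weak unstable leaf that contains a side of a strip. There are finitely many such orbits. A link is \emph{admissible} if it is $\ve$--dense and contains no exceptional orbit.

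\section{Combs}

This section has three aims:
\begin{enumerate}[(1)]
\item State the inequality between volume and alternations.
\item Order the ends of the punctured orbit space cyclically.
\item Define combs, and express the Markov property in terms of them.
\end{enumerate}

\subsection{Alternations}
Fix an admissible link $\Lambda$, a rectangle $R$, and a dividing segment $\ell$ of $R$. Choose positively oriented coordinates on $R$, with stable leaves vertical. The points of $\Lambda\cap R$ are interior to $R$, lie off $\ell$, and have distinct heights.

\defn{Alternation number} List $\Lambda\cap R$ by increasing height, and mark each point \emph{west} or \emph{east} of $\ell$. Let $a(\Lambda,\ell)$ be the number of times the mark changes.

\begin{theorem}[Alternation inequality]\label{t.alt}
For every admissible link $\Lambda$ and every dividing segment $\ell$,
$$\|M\setminus\Lambda\|\ge\frac{a(\Lambda,\ell)-3}{64}.$$
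\end{theorem}

The proof ends in Section \ref{s.degree}.

\subsection{The cyclic order}
The lifts of $\Lambda$ form a closed discrete set $\wt\Lambda\subset\cO$. Let $P$ be the universal cover of $\cO\setminus\wt\Lambda$, with the lifted foliations. The universal cover of $M\setminus\Lambda$ is $P\times\R$, and the flow translates the second factor. The group $G=\pi_1(M\setminus\Lambda)$ acts on the plane $P$, preserving the orientation and both foliations.

A small punctured disc around a point of $\wt\Lambda$ lifts to a family of half-planes in $P$. Each half-plane, up to shrinking the disc, is a \emph{cusp}. Cusps correspond to the boundary components of the universal cover $\wt M_\Lambda$ of $M_\Lambda$. A leaf of $P$ is \emph{complete} if it projects onto a whole leaf of $\cO$. All but countably many leaves of $\cO$ miss $\wt\Lambda$, and so lift to complete leaves.

\defn{The set $\cE$} It consists of the cusps and the ends of complete leaves.

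\medskip
Finitely many elements of $\cE$ can be represented by disjoint proper rays in $P$. The counterclockwise order of these rays does not depend on the choices, so $\cE$ has a $G$--invariant cyclic order. We write $[q,q']$, $[q,q')$, etc.\ for counterclockwise arcs.

We will often use the following consequence of the Jordan curve theorem. A properly embedded finite tree with ends $q_1,\dots,q_k\in\cE$, in cyclic order, cuts $P$ into $k$ regions. The $i$--th region \emph{faces} $[q_i,q_{i+1}]$: every element of $\cE$ represented by a ray in that region belongs to this arc.

\subsection{Combs and their lifts}
Put $k=\lfloor a(\Lambda,\ell)/4\rfloor$. In $\Lambda\cap R$ choose $4k$ points that alternate east, west, east, west, \dots\ as the height increases. Group them into $k$ consecutive quadruples. Name the points of a quadruple $S,W,E,N$, from bottom to top.

\defn{Comb} The \emph{comb} of a quadruple is the union of its \emph{spine}, the part of $\ell$ between the heights of $S$ and $N$, and four horizontal \emph{teeth} joining $\ell$ to $S,W,E,N$. The four points themselves are removed.

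\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=.6]
\draw[dashed] (0,-1) node[below]{$\ell^-$} -- (0,4) node[above]{$\ell^+$};
\draw[thick] (0,0)--(0,3) (0,0)--(2,0) (0,1)--(-3,1) (0,2)--(3,2) (0,3)--(-2,3);
\draw[fill=white] (2,0) circle(.1) node[right]{$S$};
\draw[fill=white] (-3,1) circle(.1) node[left]{$W$};
\draw[fill=white] (3,2) circle(.1) node[right]{$E$};
\draw[fill=white] (-2,3) circle(.1) node[left]{$N$};
\end{tikzpicture}
\caption{A comb. The lengths of the teeth play no role.}
\end{figure}

The $k$ combs are pairwise disjoint trees in ${\rm int}(R)\setminus\Lambda$. Let $\mathcal T$ be the set of their lifts to $P\times\R$. The group $G$ acts freely on $\mathcal T$, with $k$ orbits. We also view each $t\in\mathcal T$ as a tree in $P$, by projection.

The teeth of $t$ end at four cusps, again denoted $S,W,E,N$. The spine lies in a vertical leaf $\ell_t$, which is complete because $\Lambda$ contains no exceptional orbit. Call its upper and lower ends $\ell^+$ and $\ell^-$. The six \emph{marked points} of $t$ are in the cyclic order
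\begin{equation}\label{e.order}
E,\ \ell^+,\ N,\ W,\ \ell^-,\ S.
\end{equation}
The \emph{upper tripod} $Y_t$ is the smallest subtree of $t$ containing the teeth $E,N,W$. The \emph{lower tripod} is defined by the teeth $W,S,E$. The whole construction is symmetric under the \emph{half-turn}
$$E\leftrightarrow W,\qquad N\leftrightarrow S,\qquad\ell^+\leftrightarrow\ell^-.$$

Write $t\to t'$ if $t'\cup\ell_{t'}$ is disjoint from $\ell_t$ in $P$.

\begin{lemma}\label{l.markov}
If distinct $t,t'\in\mathcal T$ intersect in $P$, then $t\to t'$ or $t'\to t$.
\end{lemma}

\begin{proof}
The images of $t,t'$ in $\wt M$ lie in the interiors of two lifts of $R$. If these lifts were equal, then $t,t'$ would be intersecting lifts of the same comb, hence equal. So the lifts are distinct, and their projections to $\cO$ have a common interior point. Say that the lift containing $t'$ is reached later. By (M3), the projection of $\ell_t$ misses its interior. Hence $\ell_t$ misses $t'$ and is different from $\ell_{t'}$.
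\end{proof}

\section{A bounded cocycle}

The link $\Lambda$ and the family $\mathcal T$ remain fixed. We now:
\begin{enumerate}[(1)]
\item Associate a cocycle $c_t$ to each $t\in\mathcal T$.
\item Show that these cocycles have bounded overlap.
\end{enumerate}

Let $q=(q_1,\dots,q_4)$ be distinct points of $\cE$ in cyclic order, and set $q_5=q_1$. Give \emph{colour} $i$ to the cusps in $[q_i,q_{i+1})$.

\defn{The cocycle $c_q$} For a quadruple $v=(v_1,\dots,v_4)$ of cusps, $c_q(v)$ is the sign of the permutation formed by their colours if these are distinct. Otherwise $c_q(v)=0$.

\medskip
The function $c_q$ is alternating. It is a cocycle, because its coboundary is pulled back from an alternating function of five variables on a set with four elements.

\defn{The cocycle $c_t$} For $t\in\mathcal T$, let
$$c_t:=c_{(E,N,W,\ell^-)}+c_{(E,\ell^+,W,S)}-c_{(E,N,W,S)}.$$

Shifting $q$ by two places does not change $c_q$. Hence $c_t$ is invariant under the half-turn.

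\begin{proposition}\label{p.bounded}
For every quadruple $v$ of cusps, $\sum_{t\in\mathcal T}|c_t(v)|\le16$.
\end{proposition}

\begin{proof}
We may assume that the $v_i$ are distinct and in cyclic order. They cut $\cE$ into four \emph{gaps} $(v_i,v_{i+1}]$, and $c_q(v)\neq0$ exactly when $q$ has one point in each gap.

Suppose that $c_t(v)\ne0$. Label the gaps $g_0,g_1,g_2,g_3$ counterclockwise, with $E\in g_0$. Then $W\in g_2$. If $\alpha,\beta$ are the indicator functions of $g_1,g_3$, then
\begin{equation}\label{e.formula}
c_t(v)=\pm\big[\alpha(N)\beta(\ell^-)+\alpha(\ell^+)\beta(S)-\alpha(N)\beta(S)\big].
\end{equation}
In particular $|c_t(v)|=1$, and $N\in g_1$ or $S\in g_3$.

There are four choices for $g_0$, and the half-turn exchanges the cases $N\in g_1$ and $S\in g_3$. So it suffices to fix the labelling and show that
$$\mathcal N:=\{t\in\mathcal T:\ c_t(v)\ne0,\ E\in g_0,\ N\in g_1,\ W\in g_2\}$$
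has at most two elements. By \eqref{e.formula}, each $t\in\mathcal N$ has a marked point $z\in\{\ell^-,S\}$ in $g_3$. Let $t,t'\in\mathcal N$ be distinct, and use primes for the objects attached to $t'$.

\medskip\noindent
{\sc Claim 1:} The tripods $Y_t$ and $Y_{t'}$ intersect in $P$.

\begin{proof}[Proof of Claim $1$]
Otherwise $Y_{t'}$ lies in one region of $P\setminus Y_t$. Then $E',N',W'$ all lie in one of the arcs $[E,N]$, $[N,W]$, $[W,E]$. But each of these arcs misses one of $g_0,g_1,g_2$.
\end{proof}

\noindent
{\sc Claim 2:} If $t\to t'$, then $S\notin g_3$ and $S'\in g_3$.

\begin{proof}[Proof of Claim $2$]
The connected set $t'\cup\ell_{t'}$ lies on one side of $\ell_t$. So one of the arcs $[\ell^+,\ell^-]$, $[\ell^-,\ell^+]$ contains no marked point of $t'$.

Assume first that it is $[\ell^+,\ell^-]$, which contains $N$ and then $W$. The subarc of $g_1$ joining $N$ to $N'$ must leave this arc, and it cannot contain $W$. Hence it contains $\ell^+$, and $\ell^+\in g_1$. In the same way, the subarc of $g_2$ joining $W$ to $W'$ cannot contain $N$, so $\ell^-\in g_2$. Now \eqref{e.formula} gives $c_t(v)=\pm[\beta(S)-\beta(S)]=0$, a contradiction.

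Therefore it is $[\ell^-,\ell^+]$, which contains $z$ and then $E$. The subarc of $g_0$ joining $E$ to $E'$ cannot contain $z$, so $\ell^+\in g_0$. The subarc of $g_3$ joining $z$ to $z'$ cannot contain $E$, so $\ell^-\in g_3$. By \eqref{e.formula}, $c_t(v)=\pm[1-\beta(S)]$. Thus $S\notin g_3$.

It remains to locate $S'$. Let $C'$ be the proper curve made of the tooth $S'$ and the part of $\ell_{t'}$ below it. By Claim 1, and since $\ell_t$ misses $t'$, some tooth of $t$ meets $Y_{t'}$. The horizontal leaf of this tooth then crosses $\ell_{t'}$ at a point of $Y_{t'}$, strictly above the tooth $S'$. So this leaf misses $C'$. The leaf $\ell_t$ misses $C'$ as well. Hence $\ell_t$ and $Y_{t'}$ lie on the same side of $C'$, which gives
\begin{equation}\label{e.side}
\ell^-,\ell^+\notin(\ell'^-,S').
\end{equation}

Suppose that $S'\notin g_3$. Then $\ell'^-=z'\in g_3$, and $S'\in g_0$ because $S'$ lies between $\ell'^-$ and $E'$. The arc $[\ell^-,\ell^+]$ also runs from $g_3$ to $g_0$, and it contains neither $\ell'^-$ nor $S'$. So it is contained in $(\ell'^-,S')$. This contradicts \eqref{e.side}.
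\end{proof}

By Claim 1 and Lemma \ref{l.markov}, any two elements of $\mathcal N$ are joined by an arrow in at least one direction. Three elements could therefore be labelled so that $t_1\to t_2\to t_3$. By Claim 2, the cusp $S$ of $t_2$ would be both inside and outside $g_3$. Hence $\#\mathcal N\le2$.
\end{proof}

\section{The degree of a comb}\label{s.degree}

So far we have cocycles with bounded overlap. Here we evaluate them on the fundamental class, and deduce Theorem \ref{t.alt}.

\subsection{Spiders}
Let $Y$ be an upper or lower tripod of some $t\in\mathcal T$, and let $p$ be its branch point. For an interval $I$, write $Y^I:=\vf^I(Y)\subset P\times\R$. Diameters of subsets of $P\times\R$ will mean diameters of their images in $\wt M$.

There are finitely many tripods modulo $G$. By compactness, we can take the tubes around $\Lambda$ so thin that the following hold for all of them.
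\begin{enumerate}[(T1)]
\item[(T1)] The orbit segment $\vf^{[-s_0-1,0]}(p)$ misses the closed tubes.
\item[(T2)] Suppose that a connected subset of a lifted closed tube has diameter at most $5\ve$ and meets $Y^{[-s_0,0]}$. Then its projection to $P$ lies in a half-plane at one of the three cusps of $Y$, and this half-plane meets $Y$ only in a terminal segment of a tooth.
\end{enumerate}

Triangulate $M_\Lambda$ by simplices of diameter at most $\ve$. Since $\Lambda$ is $\ve$--dense, each vertex can be joined to $\Lambda$ by a path of length at most $2\ve$, which we call its \emph{whisker}. We require that:
\begin{enumerate}[$\circ$]
\item A whisker meets $\Lambda$ only at its endpoint, and a final segment of it lies in the weak stable leaf of that endpoint.
\item The whisker of a boundary vertex stays in the adjacent tube.
\item The orbits of the branch points of the tripods miss all edges and whiskers, and are transverse to all triangles. This is a general position condition.
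\end{enumerate}

Lift everything to $P\times\R$, deleting the endpoints of the whiskers. The whisker of a vertex $x$ of $\wt M_\Lambda$ leads to a cusp $\xi(x)$. The map $\xi$ is $G$--equivariant, and sends a boundary vertex to the cusp of its boundary component.

\defn{Spider} The \emph{spider} of a simplex of $\wt M_\Lambda$ is the union of the simplex and the whiskers of its vertices. It is connected and has diameter at most $5\ve$.

\begin{lemma}\label{l.finite}
For each $s>0$, only finitely many simplices have a spider that meets $Y^{[-s,s]}$.
\end{lemma}

\begin{proof}
In $\wt M$, finitely many spiders meet the compact set $\vf^{[-s,s]}(\overline Y)$. Fix one of them. In $\cO$ its whiskers end with vertical segments, while the legs of $Y$ end with horizontal segments. Hence the projection of the spider meets $Y$ in a compact subset of $\cO\setminus\wt\Lambda$, and only a compact part of the spider is involved. The deck group of $P\to\cO\setminus\wt\Lambda$ acts properly discontinuously, so finitely many lifts of this part meet $Y$.
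\end{proof}

\subsection{A Sperner lemma}
Given a colouring of the cusps, we colour each vertex $x$ like $\xi(x)$.

\begin{proposition}\label{p.sperner}
Let $t\in\mathcal T$, and let $q$ be one of the three quadruples in the definition of $c_t$. The number of tetrahedra of $\wt M_\Lambda$ that carry all four colours of $q$ is finite and odd.
\end{proposition}

\begin{proof}
By the half-turn symmetry, we may take $q=(E,N,W,z)$ with $z\in\{\ell^-,S\}$. The colours are
$$1=[E,N),\qquad2=[N,W),\qquad3=[W,z),\qquad4=[z,E).$$
Let $Y=Y_t$. Call a simplex \emph{active} if its spider meets $Y^{\R}$.

\medskip\noindent
{\sc Claim 1:} There is $s_1>0$ with the following properties. A simplex carrying the colours $1,2,3$ is active, and its spider misses $Y^{(-\infty,-s_1]}$. A simplex carrying the colours $1,2,4$ is active, and its spider misses $Y^{[s_1,\infty)}$.

\begin{proof}[Proof of Claim $1$]
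The spider of an inactive simplex projects into one region of $P\setminus Y$. So its cusps lie in one of $[E,N]$, $[N,W]$, $[W,E]$, and its colours lie in one of $\{1,2\}$, $\{2,3\}$, $\{3,4,1\}$. This proves the statements about activity.

Take two complete horizontal leaves crossing the spine between the teeth $W$ and $E$. Each has one end in $(N,W)$ and the other in $(S,E)$, so it separates colour $1$ from colour $3$. A spider carrying these two colours has a projection that meets both leaves.

Next, take two complete vertical leaves crossing the teeth $N$ and $W$, just west of $\ell_t$. Each has one end in $(\ell^+,N)$ and the other in $(W,\ell^-)$, so it separates colour $2$ from colour $4$. Now apply Lemma \ref{l.small}(1) to both pairs of leaves.
\end{proof}

By Claim 1 and Lemma \ref{l.finite}, the number $n$ of four-coloured tetrahedra is finite.

Call a tetrahedron \emph{late} if its spider meets $Y^{[0,\infty)}$. Let $F$ be the set of triangles that are a common face of a late and a non-late tetrahedron. Lemma \ref{l.small}(2) shows that:
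\begin{enumerate}[(F1)]
\item[(F1)] The spider of a late tetrahedron misses $Y^{(-\infty,-s_0)}$.
\item[(F2)] If a simplex lies in a late and in a non-late tetrahedron, then its spider can meet $Y^\R$ only in $Y^{[-s_0,0)}$.
\end{enumerate}
By (F2) and Lemma \ref{l.finite}, the triangles of $F$ contain finitely many active simplices.

From now on cochains have coefficients modulo $2$, and $d$ is the coboundary. Let $b_0$ be the indicator of the edges with colours $\{1,2\}$.

\medskip\noindent
{\sc Claim 2:} $n\equiv db_0(F)$.

\begin{proof}[Proof of Claim $2$]
For $i=3,4$, let $f_i$ be the indicator of the triangles with colours $\{1,2,i\}$. Counting faces shows that $db_0=f_3+f_4$, and that $df_3=df_4$ is the indicator of the four-coloured tetrahedra. Both $f_i$ vanish on boundary triangles, which have a single colour.

By Claim 1, (F1) and Lemma \ref{l.finite}, $f_4$ is nonzero on finitely many faces of late tetrahedra. Summing $df_4$ over the late tetrahedra shows that the number of late four-coloured tetrahedra is $f_4(F)$ modulo $2$. Likewise, $f_3$ is nonzero on finitely many faces of non-late tetrahedra, and the number of non-late four-coloured tetrahedra is $f_3(F)$ modulo $2$.
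\end{proof}

We compare $b_0$ with a geometric cochain. Let $\omega\subset P$ be the leg of $Y$ that goes from $p$ to $N$. Let $P_1$ be the region of $P\setminus Y$ facing $[E,N]$. For an edge $e$, let $\gamma_e$ be the projection to $P$ of the path formed by $e$ and its two whiskers. Define $b(e)$ as the sum, modulo $2$, of:
\begin{enumerate}[$\circ$]
\item the intersection number of $\gamma_e$ with $\omega$;
\item the number of ends of $\gamma_e$ that tend to $N$ inside $P_1$.
\end{enumerate}

\noindent
{\sc Claim 3:} $db(F)=1$.

\begin{proof}[Proof of Claim $3$]
In the sum of $b$ over the edges of a triangle $\tau$, each whisker is counted twice. So $db(\tau)$ is the intersection number of the projection of $\partial\tau$ with $\omega$. This is its winding number around $p$, which equals the intersection number of $\tau$ with the orbit of $p$, modulo $2$.

By (F2), this orbit meets $F$ only at times in $[-s_0,0)$. By (T1), the segment $\vf^{[-s_0-1,0]}(p)$ lies in the interior of $\wt M_\Lambda$. It starts in a non-late tetrahedron by (F1), and it ends in a late one. So it crosses $F$ an odd number of times.
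\end{proof}

\noindent
{\sc Claim 4:} $db_0(F)=db(F)$.

\begin{proof}[Proof of Claim $4$]
First let $e$ be inactive. If $\gamma_e\subset P_1$, then its cusps lie in $[E,N]$, where only $N$ has colour $2$. Both $b_0(e)$ and $b(e)$ then equal the number of ends at $N$, modulo $2$. If $\gamma_e$ lies in another region, both vanish. So $b=b_0$ on inactive edges.

Consequently $d(b+b_0)(F)$ is a finite sum: it adds up $b(e)+b_0(e)$ over the active edges $e$ that lie in an odd number of triangles of $F$. An interior edge lies in an even number of them, as one sees by going around it. So we only need to consider an active boundary edge $e$ of a triangle of $F$.

Both vertices of $e$ have the same cusp, so $b_0(e)=0$. The spider of $e$ lies in a tube, and it meets $Y^{[-s_0,0]}$ by (F2). By (T2), $\gamma_e$ lies in a half-plane at $E$, $N$ or $W$. At $E$ or $W$, both terms of $b(e)$ vanish. At $N$, the leg $\omega$ cuts the half-plane into two parts, exactly one of which lies in $P_1$. The intersection number is then odd exactly when one end of $\gamma_e$ lies in $P_1$ and the other does not. In all cases $b(e)=0$.
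\end{proof}

Claims 2--4 show that $n$ is odd.
\end{proof}

\subsection{Proof of Theorem \ref{t.alt}}
For $t\in\mathcal T$ let
$$\deg(t):=\sum_\tau c_t(\xi\tau),$$
the sum running over the positively oriented tetrahedra of $\wt M_\Lambda$. By Proposition \ref{p.sperner}, $\deg(t)$ is a signed sum of three odd numbers. So it is odd, and in particular nonzero. It is constant on $G$--orbits. Define
$$c:=\sum_{t\in\mathcal T}{\rm sign}(\deg t)\,c_t.$$
By Proposition \ref{p.bounded}, $c$ is a well-defined $G$--invariant alternating cocycle on the cusps, and $|c|\le16$.

Extend $\xi$ to an equivariant map from all points of $\wt M_\Lambda$ to the cusps, sending each boundary component to its own cusp. No continuity is needed, and the extension exists because $G$ acts freely. Evaluating $c$ on the images under $\xi$ of the vertices of a lifted singular simplex defines a singular $3$--cocycle $\xi^*c$ on $M_\Lambda$. It is bounded by $16$ and vanishes on simplices in $\partial M_\Lambda$. Hence
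$$\langle\xi^*c,[M_\Lambda,\partial M_\Lambda]\rangle\le16\,\|M\setminus\Lambda\|.$$

We compute the left side with the triangulation. Since $G$ acts freely both on tetrahedra and on $\mathcal T$,
$$\langle\xi^*c,[M_\Lambda,\partial M_\Lambda]\rangle=\sum_{t\in\mathcal T/G}|\deg(t)|\ge k\ge\frac{a(\Lambda,\ell)-3}{4}.$$
This proves the theorem.\qed

\section{Counting links of small volume}\label{s.count}

We now let the link vary. Let $m$ be the number of strips of the Markov partition, and fix an order on the rectangles.

\defn{The word $u(\Lambda)$} List the points where an admissible link $\Lambda$ meets the rectangles, one rectangle after another and by increasing height in each. Replace each point by the strip that contains it. This gives a word $u(\Lambda)$ in an alphabet of $m$ letters. A \emph{run} of a word is a maximal block of equal consecutive letters.

\begin{lemma}\label{l.word}
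The word $u(\Lambda)$ determines $\Lambda$, and it has at most $m(64\|M\setminus\Lambda\|+3)$ runs.
\end{lemma}

\begin{proof}
By (M1), each rectangle is a stack of images of strips, in an order that does not depend on $\Lambda$. On each strip the return map either preserves or reverses the order of heights, again independently of $\Lambda$. The word $u(\Lambda)$ gives the number of points in each strip and their positions in the list. It therefore determines the permutation of the list induced by the return map. This gives the itineraries of all points, which determine $\Lambda$ by (M2).

Let $r$ be the number of rectangles, so that there are $m-r$ dividing segments. Two consecutive points of one rectangle that lie in different strips are on opposite sides of some dividing segment. By Theorem \ref{t.alt}, the number of runs is at most
$$r+\sum_\ell a(\Lambda,\ell)\le r+(m-r)(64\|M\setminus\Lambda\|+3).\qedhere$$
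\end{proof}

\begin{proposition}\label{p.count}
For every $\delta>0$ there is $c>0$ such that, for all large $T$, at most $e^{\delta T}$ admissible links satisfy $\per(\Lambda)\le T$ and $\|M\setminus\Lambda\|\le cT$.
\end{proposition}

\begin{proof}
By (M2), there is $C_1$ such that the word of such a link has length at most $n:=\lfloor C_1T\rfloor$. Let $H(\eta)=-\eta\log\eta-(1-\eta)\log(1-\eta)$, and choose $\eta\in(0,\frac12)$ with $C_1(H(\eta)+\eta\log m)\le\delta$. Put $c=\eta C_1/(128m)$. By Lemma \ref{l.word}, for large $T$ the word has at most $\eta n$ runs.

A word is determined by the last positions of its runs and by their letters. So the number of possible words is at most
$$\sum_{j\le\eta n}\binom nj m^j\le e^{n(H(\eta)+\eta\log m)}\le e^{\delta T}.$$
We conclude by Lemma \ref{l.word}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
There are finitely many exceptional orbits, so part (1) follows from Proposition \ref{p.count} applied with $\delta/2$. Let $h>0$ be the topological entropy. There are $e^{(h+o(1))T}$ closed orbits of period at most $T$ \cite{Bowen72}. By Lemma \ref{l.dense}, those that are not $\ve$--dense form an exponentially small proportion. Part (2) now follows from part (1) with $\delta=h/2$.
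\end{proof}

\begin{proof}[Proof of Corollary \ref{c.surface}]
Choose $\ve'>0$ so small that an $\ve'$--dense geodesic crosses every geodesic segment of length one transversally. Such a closed geodesic is filling. By Lemma \ref{l.dense}, all but an exponentially small proportion of closed geodesics are therefore filling. The complement of a primitive filling geodesic is hyperbolic \cite{FH}, and its volume is at most a constant times the length \cite{BePS}. The lower bound follows from part (2) of the Main Theorem and (V2).
\end{proof}

\section{Flows with positive entropy}

In this last section we prove Theorem \ref{t.general}. We:
\begin{enumerate}[(1)]
\item Find, in the given flow, a horseshoe of a prescribed combinatorial type.
\item Use surgery to make its embedding independent of the flow.
\item Place closed orbits of an Anosov flow inside it.
\end{enumerate}

\subsection{Types of horseshoes}\mbox{}

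\defn{Type} A \emph{type} $\Gamma$ is a finite directed graph together with, at each vertex, a linear order on the outgoing edges and a linear order on the incoming edges.

\medskip
Assign a square to each vertex. In it, draw disjoint vertical strips for the outgoing edges, from left to right. Also draw disjoint horizontal strips for the incoming edges, from bottom to top. No strip touches the sides parallel to it. Each edge maps its vertical strip onto its horizontal strip by an affine map with positive diagonal linear part.

Thicken the squares and join them by the mapping cylinders of these maps. The result is a handlebody $V(\Gamma)$, in which each primitive cycle $w$ of $\Gamma$ defines a knot $K_w$. We write $|w|$ for the length of $w$. Collapsing the vertical direction turns $V(\Gamma)$ into an orientable template, in the sense of \cite{BW,GHS}.

A flow \emph{contains $\Gamma$ in an open set $U$} if there are an embedding $V(\Gamma)\subset U$ and distinct closed orbits $\gamma_w\subset U$ such that:
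\begin{enumerate}[$\circ$]
\item $\per(\gamma_w)/|w|$ is bounded;
\item every finite union of orbits $\gamma_w$ is ambient isotopic, within $U$, to the union of the corresponding knots $K_w$.
\end{enumerate}
We need two types.
\begin{enumerate}[$\circ$]
\item $\Gamma_2$ has one vertex and two loops $0,1$. The loop $0$ is first in both orders.
\item $\Gamma_*$ has two vertices, a loop at each, and one edge in each direction between them. At both vertices the loop is the first outgoing edge. It is the first incoming edge at one vertex, and the last at the other.
\end{enumerate}

\begin{lemma}\label{l.horseshoe}
Suppose that a flow on an oriented $3$--manifold has a hyperbolic closed orbit $\gamma_0$ with a transverse homoclinic orbit. Then it contains $\Gamma_2$ and $\Gamma_*$ in every neighbourhood of these two orbits, and the orbits $\gamma_w$ are homoclinically related to $\gamma_0$.
\end{lemma}

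\begin{proof}
The Birkhoff--Smale theorem gives a horseshoe with two branches $a,b$ in the neighbourhood. Restrict to the rectangle where the itinerary reads $aaaa$, and to the two first returns with itineraries $aaaabb$ and $aaaabaab$. Each contains an even number of both letters, so it preserves the stable and the unstable orientation. Up to reflecting the vertical direction, we obtain the type $\Gamma_2$. The statement about isotopies is the template theorem of Birman \& Williams \cite{BW}, see also \cite[Chapter 2]{GHS}.

It remains to find $V(\Gamma_*)$ inside $V(\Gamma_2)$. In the square of $\Gamma_2$, the horizontal order is the lexicographic order of future itineraries. The vertical order is the lexicographic order of past itineraries, read backwards. Let $Q_1,Q_2$ be the rectangles where the itinerary at times $-4,\dots,3$ is $0^8$ and $(01)^4$, respectively. Consider the words
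$$0^9,\qquad0^7(01)^4,\qquad(01)^5,\qquad(01)^4\,1\,0^8.$$
Each begins and ends with $0^8$ or $(01)^4$, and has no other occurrence of these blocks. So they define four branches of the first return map to $Q_1\cup Q_2$, with disjoint tubes.

At both rectangles, the block is followed by $0$ along the loop and by $1$ along the other outgoing edge. At $Q_1$, the block is preceded by $0$ along the loop and by $1$ along the other incoming edge. At $Q_2$ these two letters are exchanged. This is the type $\Gamma_*$.
\end{proof}

\subsection{Surgery on three orbits}
Let $K_1,K_2,K_3\subset V(\Gamma_*)$ be the knots of the two loops and of the cycle of length two. In each square, the loop is the leftmost periodic orbit and $K_3$ is the rightmost one. Trim the squares along the vertical lines through these orbits. We get a handlebody $V$ of genus three, with $K_1,K_2,K_3\subset\partial V$ and all other $K_w$ in the interior.

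\defn{Standard embedding} Draw the band along $K_3$ as a planar annulus. Attach the two loops as untwisted ears on its outer side, one returning from below and the other from above. This embeds $V$ in $S^3$. The knots $K_1,K_2,K_3$ bound the three holes of the picture. These are disjoint discs that cut $S^3\setminus{\rm int}(V)$ into a ball.

\begin{lemma}\label{l.surgery}
For every embedding of $V$ in a closed oriented $3$--manifold $M$ and every union $\Lambda$ of finitely many disjoint knots in ${\rm int}(V)$,
$$\|M\setminus(\Lambda\cup K_1\cup K_2\cup K_3)\|\ge\|S^3\setminus\Lambda\|,$$
where $V\subset S^3$ is the standard embedding.
\end{lemma}

\begin{proof}
Push each $K_i$ slightly out of $V$, along an annulus. Perform Dehn surgery on the pushed knots, with the slopes given by these annuli, and call the result $M'$. In $M'\setminus{\rm int}(V)$, the original curves $K_i$ bound disjoint discs.

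The union of $V$ with neighbourhoods of these discs is obtained from $V$ by attaching $2$--handles along $K_1,K_2,K_3$. It is therefore the same ball as for the standard embedding. Collapsing the complement of this ball gives a degree one map from the exterior of $\Lambda$ in $M'$ to its exterior in $S^3$. Now use both parts of (V1).
\end{proof}

The standard embedding of $\Gamma_*$ is the template $\mathcal V$ of Ghrist \cite{Ghrist}. We use the following theorem about it \cite[Section 3.3]{GHS}: \emph{every orientable template embedded in $S^3$ is isotopic to a subtemplate of $\mathcal V$.}

\begin{lemma}\label{l.universal}
Let $V(\Gamma_2)$ be embedded in $S^3$, and let $L_1$ be a finite union of disjoint knots in its complement. There are $C>0$, a finite union $L_2$ of knots of $\Gamma_*$, and an injection $w\mapsto w'$ from the primitive cycles of $\Gamma_2$ to those of $\Gamma_*$, with the following properties: $|w'|\le C|w|$, and $K_{w'}\cup L_2$ in the standard embedding is isotopic to $K_w\cup L_1$.
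\end{lemma}

\begin{proof}
Thicken each component of $L_1$ to an annulus. Join these annuli to the template of $\Gamma_2$ by additional strips, so as to form one orientable template that carries $L_1$ and all the $K_w$ as closed orbits. Apply Ghrist's theorem to it. Each strip of the resulting subtemplate crosses the branch lines of $\mathcal V$ a bounded number of times, which gives the bound on $|w'|$.
\end{proof}

\subsection{Proof of Theorem \ref{t.general}}\mbox{}

\medskip\noindent
{\sc Step 1:} \emph{The flow contains $\Gamma_*$, with orbits homoclinically related to $\mu$.}

By the Ruelle inequality, $\mu$ is hyperbolic. We use the following from \cite[Theorems 1.1 and 9.1, Lemma 10.2]{BCL}. There is a topological Markov flow that codes $\vf$, and the coding is finite-to-one on its regular set, which contains the periodic orbits. The measure $\mu$ lifts to an ergodic measure on an irreducible component. All ergodic measures on this component project to hyperbolic measures that are homoclinically related.

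The component has positive entropy, so it has infinitely many periodic orbits. Hence $\vf$ has two distinct hyperbolic closed orbits that are homoclinically related to each other and to $\mu$. By the inclination lemma, each has a transverse homoclinic orbit. Now apply Lemma \ref{l.horseshoe}.

\medskip\noindent
{\sc Step 2:} \emph{A model in $S^3$.}

Let $M_0$ be the mapping torus of $\left[\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right]$ with its Anosov suspension flow, and let $J_0$ be the orbit of the origin. Then $M_0\setminus J_0$ is the complement of the figure-eight knot $J\subset S^3$. Every other closed orbit has nonzero linking number with $J$, since it crosses the fibres positively.

Choose an admissible link $L_0\subset M_0\setminus J_0$. By Lemma \ref{l.horseshoe}, the suspension flow contains $\Gamma_2$ in the complement of $J_0\cup L_0$. There are at least $2^n/2n$ primitive cycles $w$ of length $n$, for large $n$. Apart from finitely many $w$, the links $\gamma_w\cup L_0$ are admissible, and they have period $O(n)$. Apply Proposition \ref{p.count} with $\delta$ small, together with (V1). We obtain $c_1>0$ such that, for large $n$, at least $2^{n/2}$ of these cycles satisfy
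\begin{equation}\label{e.model}
\|S^3\setminus(K_w\cup L_0\cup J)\|\ge\|M_0\setminus(\gamma_w\cup L_0)\|\ge c_1n.
\end{equation}

\medskip\noindent
{\sc Step 3:} \emph{Transfer to $M$.}

Apply Lemma \ref{l.universal} with $L_1=L_0\cup J$. Each component of $K_{w'}\cup L_2$ has nonzero linking number with another component. On the other hand, each $K_i$ bounds a disc that misses all other knots of $\Gamma_*$. So $K_{w'}\cup L_2$ contains none of $K_1,K_2,K_3$, and it lies in ${\rm int}(V)$.

Let $L$ be the link of $\vf$ that corresponds, by Step 1, to $L_2\cup K_1\cup K_2\cup K_3$. For the cycles in \eqref{e.model}, Lemma \ref{l.surgery} gives
$$\|M\setminus(L\cup\gamma_{w'})\|\ge\|S^3\setminus(L_2\cup K_{w'})\|\ge c_1n.$$
The orbits $\gamma_{w'}$ are distinct and have period at most $C_2n$, for some constant $C_2$. Taking $n=\lfloor T/C_2\rfloor$ proves the theorem.\qed

\medskip
The vector field was assumed non-singular only to quote \cite{BCL} in Step 1. The coding has since been extended to vector fields with zeros \cite{BCLLY}.

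\appendix
\section{Standard proofs}\label{app}

\begin{proof}[Proof of Lemma \ref{l.small}]
Choose $\ve$ from the local product structure, as follows. If $x,y\in\wt M$ and $d(x,y)\le5\ve$, there is a point $z$ in the strong unstable manifold of $x$ and in the weak stable manifold of $y$, within distance $1$ of both along these manifolds. We ask the same for the reversed flow. There are then $C,\lambda>0$ such that
$$d(\vf^{-s}x,\vf^{-s}z)\le Ce^{-\lambda s}\quad\text{and}\quad d(\vf^sy,\vf^sz)\le C\qquad\text{for all }s\ge0.$$

(1) Let $x=\vf^s(q)$ with $q\in R$ and $s\ge0$. In $\cO$, the vertical leaf of $y$ meets the horizontal leaf of $q$ at the projection of $\vf^{-s}z$. This point is arbitrarily close to $q$ when $s$ is large, uniformly in $q$ and $y$. But two distinct vertical leaves crossing $R$ meet each horizontal leaf of $R$ once each, at points whose distance is bounded below. The horizontal case follows by reversing time.

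(2) Let $x=\vf^s(q)$ and $y=\vf^{-s'}(q')$ with $q,q'\in R$. Then $\vf^{-s}z$ and $\vf^{s'}z$ are within distance $C$ of $R$. The action of $\R$ on $\wt M$ is proper, so $s+s'$ is bounded. The bound is uniform because there are finitely many lifts of rectangles modulo deck transformations.
\end{proof}

\begin{lemma}\label{l.dense}
Let $\vf$ be a transitive Anosov flow with entropy $h$. For every $\ve'>0$ there is $h'<h$ such that, for large $T$, at most $e^{h'T}$ closed orbits of period at most $T$ fail to be $\ve'$--dense.
\end{lemma}

\begin{proof}
Cover $M$ by finitely many open balls of radius $\ve'/2$. An orbit that is not $\ve'$--dense misses one of them. The orbits missing a given ball form a compact invariant set $K\neq M$. By expansiveness, $\vf|_K$ has a measure of maximal entropy, and the growth rate of its closed orbits is at most its entropy \cite{BoW}. The flow on $M$ has a unique measure of maximal entropy, which is fully supported \cite{Bowen74}. Hence $\vf|_K$ has entropy smaller than $h$.
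\end{proof}

\end{document}
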